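\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title{Petersson norms of Rankin--Cohen brackets of large order\\ on Hermitian symmetric spaces}
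\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Rankin--Cohen brackets of signature $(k,0,\ldots,0)$ of two fixed cusp forms as $k\to\infty$.
For every lattice in $SU(r,s)$, $SO^*(2m)$ or $SO_0(2,m)$ of large dimension, and for forms of equal weight, we prove an asymptotic formula with a power saving for the Petersson norm of the bracket, with no averaging over $k$.
Consequently the brackets of large order are injective on symmetric or alternating tensors of cusp forms, and on a ball quotient of large dimension the $L^4$- and $L^2$-norms are equivalent on the representation generated by a cusp form.
In every dimension we also prove a bound of Weyl type.
\end{abstract}

\section{Introduction}

Our aim is to determine the size of the images of automorphic forms under differential symmetry breaking operators for tensor products.

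We start with the upper half plane. Let $f,g$ be cusp forms of weights $\lambda,\mu$ for a lattice in $SL(2,\BR)$. Their Rankin--Cohen bracket \cite{C,R}
\begin{equation}\label{formula_RC}
[f,g]_k:=N_k(\lambda,\mu)^{-\frac12}\sum_{j=0}^k(-1)^j\binom{k}{j}\frac{f^{(k-j)}g^{(j)}}{(\lambda)_{k-j}(\mu)_j},
\qquad N_k(\lambda,\mu):=\frac{k!\,(\lambda+\mu+k-1)_k}{(\lambda)_k(\mu)_k},
\end{equation}
is a cusp form of weight $\lambda+\mu+2k$. Here $(\lambda)_j$ is the rising factorial.
Let $a_k(f,g)$ be the square of its Petersson norm, normalized as in (\ref{formula_ak}) below.
For Hecke eigenforms, $a_k(f,g)$ is a weighted mean of the central values $L(\frac12,f\times g\times h)$ over the eigenforms $h$ of this one weight.
The bound $a_k\ll k$ corresponds to the convexity bound, and $a_k\ll k^{1/3+\varepsilon}$ to the Weyl bound, which Blomer--Jana--Nelson \cite{BJN} proved for $SL(2,\BZ)$.
The Lindel\"of hypothesis predicts $a_k\ll k^{\varepsilon}$, and this is open.

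The same question makes sense on every Hermitian symmetric space. We show that in large dimension it has a complete answer. For the unit ball it reads as follows.

\begin{theorem}\label{thm_intro}
Let $n>360$, let $\Gamma\subset SU(1,n)$ be any lattice, and let $f,g$ be cusp forms for $\Gamma$ of the same integral weight $\lambda>n$. Then there exists $\delta>0$ such that
\[ a_k(f,g)=\Vert f\Vert^2\Vert g\Vert^2+(-1)^k|\langle f,g\rangle|^2+O(k^{-\delta}). \]
\end{theorem}

In particular, the Lindel\"of bound on average holds for the trilinear periods at each single weight. No arithmetic assumption is made on $\Gamma$.
The same formula holds for the groups $SU(r,s)$, $SO^*(2m)$ and $SO_0(2,m)$ of large dimension (Theorem \ref{main_thm}).
For all $n\ge 1$ we prove $a_k\ll k^{1/(2n+1)}$ (Theorem \ref{main_thm2}).

Rankin--Cohen brackets on general Hermitian symmetric spaces are studied in, e.g., \cite{KP2,PZ}.
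On square-integrable holomorphic functions, their norms and their inverses (holographic operators) are given by Kobayashi--Pevzner \cite{KP3} and Nakahama \cite{N3,N}.
The paper \cite{N}, which is our starting point, names automorphic forms as an area where this theory should be useful.
A cusp form is not square-integrable on the symmetric space, so the norms of its brackets are not determined by representation theory alone.

Trilinear periods on hyperbolic surfaces are estimated by Bernstein--Reznikov \cite{BR1,BR2}, who expand a fourfold product in two ways.
For holomorphic forms the resulting crossing equation is made explicit by Kravchuk--Maz\'a\v{c}--Pal \cite{KMP}.
From it, Adve et al.\ \cite{A} obtain the Weyl bound in the spectral aspect for all lattices in $SL(2,\BR)$, and they leave the weight aspect for later work.
Our proof of Theorem \ref{main_thm2} follows this strategy. Wilson polynomials appear in it, as they do in the Racah coefficients of $\mathfrak{su}(1,1)$ \cite{G}.
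In higher rank, Nelson--Venkatesh \cite{NV} evaluate Gan--Gross--Prasad periods on average over long ranges of archimedean parameters.

The crossing argument needs an interval of $k$ of length $k^{1/(2n+1)}$, and so it does not isolate a single $k$ in any dimension.
We do this by a circle method on the group $SU(2)$ which commutes with $SU(1,n)$ in the oscillator representation \cite{KV}.
The crossing equation evaluates the major arcs. On the minor arcs we prove a new inequality in the Fock space (Proposition \ref{prop_minor}), and its application uses only the boundedness of cusp forms.
Its guiding idea is that the large values of the characteristic function of a vector lie on a sparse, nearly commuting set. This idea is familiar from the theory of stabilizer states (see, e.g., \cite{GNW}).

The contents are as follows.
Section \ref{section_prelim} fixes the notation, and Section \ref{section_main} states the main theorems.
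Section \ref{section_short} treats averages over short intervals.
Section \ref{section_Fock} proves the inequality in the Fock space, and Section \ref{section_proof} combines the two.

\section{Preliminaries}\label{section_prelim}

For the facts recalled in the first two subsections, see \cite{FK,K}.

\subsection{Hermitian symmetric spaces and linear balls}

Let $G$ be a simple Lie group of Hermitian type inside its simply connected complexification.
Let $D\simeq G/K$ be the bounded symmetric domain in $\fp^+$, with generic norm $h$ and genus $p$.
For an integer $\lambda\ge p$, let $(\tau_\lambda,\cO_\lambda(D))$ be the representation of $G$ on holomorphic functions of weight $\lambda$, so that $|f(z)|^2h(z,\overline z)^\lambda$ transforms as a function on $D$.

We choose a subdiagram of type $A_n$ of the Dynkin diagram which has the noncompact simple root at one end. Let $S\simeq SU(1,n)$ be the corresponding subgroup, with Lie algebra $\fs$.
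Then $B:=S.0$ is the unit ball of a subspace $\BC^n\subset\fp^+$ consisting of elements of rank at most one. We have $h(z,\overline z)=1-|z|^2$ on $B$, and $n<p$.
We take $n$ as large as possible:
\[
\begin{array}{c|cccccc}
G\ (\text{locally}) & SU(r,s) & SO^*(2m) & SO_0(2,m) & Sp(r,\BR) & E_{6(-14)} & E_{7(-25)} \\ \hline
n & \max(r,s) & m-1 & \lfloor m/2\rfloor & 1 & 5 & 6
\end{array}
\]

Let $\cP_\lambda$ be the space of polynomials on $\BC^n$, with the inner product in which the monomials are orthogonal and $\Vert z^\alpha\Vert^2=\alpha!/(\lambda)_{|\alpha|}$.
This is a multiple of the inner product of $L^2(B,(1-|z|^2)^{\lambda-n-1}dz)$, and $\cP_\lambda$ is an irreducible unitary $\fs$-module.
Through Taylor expansions, the inner product extends to an $\fs$-invariant pairing of holomorphic functions on $B$ with polynomials.

\subsection{Tensor products and Rankin--Cohen brackets}

Let $\lambda,\mu\ge p$ be integers. We have an orthogonal decomposition into inequivalent irreducible $\fs$-modules
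\begin{equation}\label{formula_decomp}
\cP_\lambda\otimes\cP_\mu=\bigoplus_{k\ge0}V_k,\qquad V_k\simeq\cP(\BC^n)\otimes E_k\quad\text{as graded spaces}.
\end{equation}
Here $E_k\subset V_k$ is the space of homogeneous polynomials of degree $k$ in $x-y$. Let $\pr_k$ be the projection onto $V_k$.
The vector $(x_1-y_1)^k$ has squared norm $N_k(\lambda,\mu)$, and we denote its normalization by $v_k$.

For $f\in\cO_\lambda(D)$, $g\in\cO_\mu(D)$ and $e\in\fp^+$ of rank one, let $[f,g]_k(z;e)$ be given by (\ref{formula_RC}), with the derivatives taken at $z$ in the direction $e$.
Regarded as a function of $z$ with values in polynomials in $e$, this is the symmetry breaking operator onto the summand of signature $(k,0,\ldots,0)$ of the tensor product.
When $D$ is a ball, these are all the summands. We have $[f,g]_k(0;e_1)=\langle f|_B\otimes g|_B,v_k\rangle$.

\subsection{Cusp forms}

Let $\Gamma\subset G$ be a lattice, and let $X:=\Gamma\backslash G$ carry the invariant probability measure.
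The space $\cS_\lambda$ of cusp forms consists of the $\Gamma$-invariant $f\in\cO_\lambda(D)$ for which $|f|^2h^\lambda$ is bounded. It is finite-dimensional.
For $\gamma\in X$ we put $f_\gamma:=(\tau_\lambda(\gamma^{-1})f)|_B$. Then
\begin{equation}\label{formula_bdd}
|f_\gamma(z)|^2\le C_f(1-|z|^2)^{-\lambda}\qquad(\gamma\in X,\ z\in B).
\end{equation}
The Petersson norm is $\Vert f\Vert^2:=\int_X|f_\gamma(0)|^2d\gamma$. For $f\in\cS_\lambda$ and $g\in\cS_\mu$ we define
\begin{equation}\label{formula_ak}
a_k(f,g):=\int_X|\langle f_\gamma\otimes g_\gamma,v_k\rangle|^2\,d\gamma.
\end{equation}
By Schur orthogonality for $K$, this is the squared Petersson norm of the vector-valued cusp form $[f,g]_k$, divided by the dimension of its fiber.

The functions $\gamma\mapsto\langle f_\gamma\otimes g_\gamma,v\rangle$ are bounded by (\ref{formula_bdd}). Hence their $L^2$-norms define an $\fs$-invariant form in $v$, and Schur's lemma gives
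\begin{equation}\label{formula_Schur}
\int_X|\langle f_\gamma\otimes g_\gamma,v\rangle|^2\,d\gamma=\sum_ka_k(f,g)\Vert\pr_kv\Vert^2\qquad(v\in\cP_\lambda\otimes\cP_\mu).
\end{equation}
In the same way, $\int_X|\langle f_\gamma,v\rangle|^2d\gamma=\Vert f\Vert^2\Vert v\Vert^2$ for $v\in\cP_\lambda$.

The Casimir operator of $S$ is self-adjoint on $L^2(X)^{K\cap S}$. We write its spectral values as
\[ s(n-s)=\tfrac{n^2}4+\nu^2,\qquad s=\tfrac n2+i\nu,\qquad \nu\in[0,\infty)\cup i\bigl[0,\tfrac n2\bigr], \]
normalized so that the corresponding spherical function on $B$ is
\begin{equation}\label{formula_spherical}
{}_2F_1(s,n-s;n;-t),\qquad t=\frac{|z|^2}{1-|z|^2}.
\end{equation}
The representation of $G$ on the orthogonal complement of the constants in $L^2(X)$ has a spectral gap \cite{Be}, so one of its tensor powers is tempered \cite{Co}.
This property passes to $S$. Therefore there exists $\eta\in(0,\frac n2]$ such that
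\begin{equation}\label{formula_gap}
|\Im\nu|\le\tfrac n2-\eta\quad\text{on the orthogonal complement of the constants.}
\end{equation}
In what follows, implied constants may depend on $G,\Gamma,f,g$.

\section{Main theorems}\label{section_main}

Let $n$ be as in the table, and let $\eta$ be as in (\ref{formula_gap}).

\begin{theorem}\label{main_thm}
Suppose $n>360$. Then for every lattice $\Gamma\subset G$ and all $f,g\in\cS_\lambda$, we have
\[ a_k(f,g)=\Vert f\Vert^2\Vert g\Vert^2+(-1)^k|\langle f,g\rangle|^2+O\bigl(k^{-\eta}+k^{-\frac14+\frac{90}n}\bigr). \]
\end{theorem}

\begin{corollary}
Suppose $n>360$. For $\Psi\in\cS_\lambda\otimes\cS_\lambda$ with $\Psi(y,x)=(-1)^k\Psi(x,y)$, define $a_k(\Psi)$ as in (\ref{formula_ak}). Then $a_k(\Psi)=(2+o(1))\Vert\Psi\Vert^2$ uniformly in $\Psi$.
In particular, the $k$-th bracket is injective on $\operatorname{Sym}^2\cS_\lambda$ for all large even $k$, and on $\bigwedge^2\cS_\lambda$ for all large odd $k$.
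\end{corollary}

This follows by polarization in $f$ and in $g$. Next, Theorem \ref{main_thm} shows that $a_k(f,f)$ is bounded. Applying (\ref{formula_Schur}) to $v\otimes v$, we get the following.

\begin{corollary}
Let $G=SU(1,n)$ with $n>360$, and let $\pi\subset L^2(\Gamma\backslash G)$ be the representation generated by $f\in\cS_\lambda$.
Then there exists $C$ such that $\Vert\phi\Vert_{L^4}\le C\Vert\phi\Vert_{L^2}$ for all $\phi\in\pi$.
\end{corollary}

The second theorem has no restriction on $G$, and allows different weights.

\begin{theorem}\label{main_thm2}
Let $f\in\cS_\lambda$, $g\in\cS_\mu$, and let $k_0^{1/(2n+1)}\le H\le k_0$. Let $\omega$ be a smooth function supported in $[k_0/2,2k_0]$ such that
\begin{equation}\label{formula_omega}
|\omega^{(j)}(x)|\ll_jH^{-j}\bigl(1+|x-k_0|/H\bigr)^{-2}\qquad(j\ge0).
\end{equation}
Then we have
\[ \frac1H\sum_k\omega(k)\bigl(a_k(f,g)-\Vert f\Vert^2\Vert g\Vert^2\bigr)\ll k_0^{-\eta}+k_0^{\frac12}H^{-n-\frac12}. \]
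If $\lambda=\mu$, the same bound holds with $(-1)^ka_k(f,g)-|\langle f,g\rangle|^2$ in the parentheses.
\end{theorem}

Since $a_k\ge0$, taking $H$ to be a large multiple of $k_0^{1/(2n+1)}$ gives the following.

\begin{corollary}
We have $a_k(f,g)\ll k^{1/(2n+1)}$. If $f,g\ne0$, the gaps between the $k$ with $[f,g]_k\ne0$ are $O(k^{1/(2n+1)})$.
\end{corollary}

\begin{remark}
We have not optimized the constants $90$ and $360$.
Theorem \ref{main_thm} does not cover $Sp(r,\BR)$, the exceptional groups, or unequal weights. Signatures with more than one row are not treated in this paper.
\end{remark}

\section{Averages over short intervals}\label{section_short}

In this section we prove Theorem \ref{main_thm2}.
The function $u_f(\gamma):=|f_\gamma(0)|^2$ is a smooth vector in $L^2(X)^{K\cap S}$. Let $\sigma_{f,g}$ be the spectral measure of the pair $(u_f,u_g)$, in the variable $\nu$.
It has finite moments of all orders, and its mass at $\nu=in/2$ is $\Vert f\Vert^2\Vert g\Vert^2$. Let
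\[ w_k(\nu):={}_4F_3\biggl(\begin{matrix}-k,\ k+\lambda+\mu-1,\ \frac n2+i\nu,\ \frac n2-i\nu\\ n,\ \lambda,\ \mu\end{matrix};1\biggr) \]
be the Wilson polynomial with parameters $(\frac n2,\frac n2,\lambda-\frac n2,\mu-\frac n2)$. Note that $w_k(in/2)=1$.

\subsection{Proof of the crossing equation}

\begin{lemma}\label{lem_crossing}
\begin{enumerate}
\item We have $a_k(f,g)=\int w_k(\nu)\,d\sigma_{f,g}(\nu)$.
\item For $T\ge1$, we have $\int_{T\le\nu\le2T}e^{\pi\nu}\,d|\sigma_{f,g}|\ll T^{\lambda+\mu+n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We restrict all functions to the disc $B\cap\BC e_1$. With $t$ as in (\ref{formula_spherical}), let
\[ \Phi(t):=(1-|z|^2)^\mu\int_X|f_\gamma(0)g_\gamma(z)|^2\,d\gamma=\int{}_2F_1(s,n-s;n;-t)\,d\sigma_{f,g}. \]
Its Taylor coefficients are
\begin{equation}\label{formula_Phi}
\Phi_m=\frac{(-1)^m}{(n)_m\,m!}\int(s)_m(n-s)_m\,d\sigma_{f,g}.
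\end{equation}
By (\ref{formula_Schur}), we also have $\Phi=\sum_ka_k\beta_k$ as formal power series in $t$, where
\[ \beta_k(t):=(1-|z|^2)^\mu\bigl\Vert\pr_k\bigl(1\otimes(1-y_1\overline z)^{-\mu}\bigr)\bigr\Vert^2. \]
The series $\beta_k$ has order exactly $k$ in $t$.

On the disc, the multiplication $M$ by $(x_1-y_1)^m$ intertwines the tensor product of weights $(\lambda+m,\mu+m)$ with that of weights $(\lambda,\mu)$. Hence $MM^*$ acts on the $k$-th summand by
\[ c_{k,m}=\frac{N_k(\lambda,\mu)}{N_{k-m}(\lambda+m,\mu+m)}=\frac{(-1)^m(-k)_m(k+\lambda+\mu-1)_m}{(\lambda)_m(\mu)_m}, \]
which is read as $0$ for $k<m$. On reproducing kernels, $M^*$ sends $1\otimes(1-y_1\overline z)^{-\mu}$ to $(-\overline z)^m\,1\otimes(1-y_1\overline z)^{-\mu-m}$.
Taking norms, we get $\sum_kc_{k,m}\beta_k=t^m$. Therefore $a_k=\sum_mc_{k,m}\Phi_m$, and (\ref{formula_Phi}) gives the formula.

(2) By the Cauchy--Schwarz inequality we may assume $f=g$. For $z,w$ in the disc, the invariance under $S$ gives
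\[ (1-|z|^2)^\lambda(1-|w|^2)^\lambda\int_X|f_\gamma(z)f_\gamma(w)|^2\,d\gamma=\Phi\biggl(\frac{|z-w|^2}{(1-|z|^2)(1-|w|^2)}\biggr). \]
Comparing the coefficients of $z^m\overline w^m$, we get
\[ (-1)^m\Phi_m=\int_X|f_\gamma(0)|^2\,\biggl|\frac{f_\gamma^{(m)}(0)}{m!}\biggr|^2d\gamma\le C_f\Vert f\Vert^2\frac{(\lambda)_m}{m!}. \]
Thus $\int(s)_m(n-s)_m\,d\sigma_{f,f}\ll(\lambda)_m(n)_m$, and the integrand is non-negative on the spectrum.
Let $m=\lceil4T^2\rceil$. For $T\le\nu\le2T$, Stirling's formula gives $|(s)_m|^2\gg\Gamma(m+\frac n2)^2e^{\pi\nu}T^{1-n}$.
Since $(\lambda)_m(n)_m/\Gamma(m+\frac n2)^2\asymp m^\lambda$, the claim follows.
\end{proof}

\subsection{Estimates of Wilson polynomials}

We use three known facts. Put $\Sigma:=\lambda+\mu$ and
\[ \mathbf c(\nu):=\frac{\Gamma(2i\nu)}{\Gamma(\frac n2+i\nu)^2\,\Gamma(\lambda-\frac n2+i\nu)\,\Gamma(\mu-\frac n2+i\nu)}, \]
so that $|\mathbf c(\nu)|\asymp e^{\pi\nu}\nu^{\frac32-\Sigma}$ for $\nu\ge1$.
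The recurrence relation \cite[Section 9.1]{KLS} is
\begin{gather}
(\cL w)_k:=-A_k(w_{k+1}-w_k)+C_k(w_k-w_{k-1})=\bigl(\tfrac{n^2}4+\nu^2\bigr)w_k, \label{formula_rec}\\
A_k=\frac{(k+\Sigma-1)(k+n)(k+\lambda)(k+\mu)}{(2k+\Sigma-1)(2k+\Sigma)},\qquad
C_k=\frac{k(k+\lambda-1)(k+\mu-1)(k+\Sigma-n-1)}{(2k+\Sigma-2)(2k+\Sigma-1)}. \notag
\end{gather}
The norm formula \cite[Section 9.1]{KLS} gives $\int_0^\infty w_k^2|\mathbf c|^{-2}d\nu\asymp k^{1-2n}$ for $k\ge 1$.
Finally, by Wilson \cite{W}, for fixed $\nu>0$ we have
\begin{equation}\label{formula_Wilson}
k^nw_k(\nu)=2\Gamma(n)\Gamma(\lambda)\Gamma(\mu)\Re\bigl(k^{2i\nu}\mathbf c(\nu)\bigr)+o(1)\qquad(k\to\infty).
\end{equation}

\begin{lemma}\label{lem_Wilson}
There exists $c>0$ such that the following hold for $k\ge1$.
\begin{enumerate}
\item $|w_k(\nu)|\ll k\,|\mathbf c(\nu)|$ for $\nu\ge1$.
\item $|w_k(\nu)|\ll k^{-n}|\mathbf c(\nu)|$ for $1\le\nu\le ck$.
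\item $|w_k(\nu)|\ll_\varepsilon k^{-n+2|\Im\nu|+\varepsilon}$ for $\nu\in[0,1]\cup i[0,\frac n2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On an interval of length one, the maximum of a polynomial of degree $2k$ is at most $2k+1$ times its $L^2$-norm. We apply this on $[\nu,\nu+1]$ and use the norm formula.

(2) Put $y_k:=k^nw_k$ and $z_k:=k^n(k(w_{k+1}-w_k)+nw_k)$. Since $4A_k=k^2+O(k)$ and $4(A_k-C_k)=(2n+1)k+O(1)$, the recurrence becomes
\begin{equation}\label{formula_system}
\begin{split}
y_{k+1}&=y_k+k^{-1}z_k+O\bigl(k^{-2}(|y_k|+|z_k|)\bigr),\\
z_{k+1}&=z_k-4\nu^2k^{-1}y_{k+1}+O\bigl(k^{-2}(|z_k|+(1+|\nu|^2)(|y_k|+|y_{k+1}|))\bigr).
\end{split}
\end{equation}
Let $Y_k:=2\nu y_k$ and $\epsilon_k:=2\nu/k$. The map $(Y,z)\mapsto(Y+\epsilon z,\,z-\epsilon(Y+\epsilon z))$ preserves $Y^2+\epsilon Yz+z^2$.
Hence $\mathcal E_k:=Y_k^2+\epsilon_kY_kz_k+z_k^2$ satisfies $\mathcal E_{k+1}=(1+O(\nu/k^2))\mathcal E_k$ for $k\ge\nu/c$.
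If $c$ is small, it follows that $\mathcal E_k$ converges to a limit $\mathcal E_\infty$, and that $Y_k^2\ll\mathcal E_k\ll\mathcal E_\infty$ for $k\ge\nu/c$.
As $k\to\infty$, the vector $(Y_k,z_k)$ turns at each step by an angle asymptotic to $\epsilon_k$. These angles tend to $0$ and have a divergent sum, so $\mathcal E_\infty=\limsup Y_k^2$.
By (\ref{formula_Wilson}), this is $O(\nu^2|\mathbf c(\nu)|^2)$.

(3) Let $\varrho^2:=4|\nu|^2+\varepsilon^2$. By (\ref{formula_system}), the norm $(\varrho^2y_k^2+z_k^2)^{1/2}$ grows at each step by a factor of at most
\[ 1+\frac{|\varrho^2-4\nu^2|}{2\varrho k}+O_\varepsilon(k^{-2})\le1+\frac{2|\Im\nu|+\varepsilon}k+O_\varepsilon(k^{-2}).\qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{main_thm2}}

Let $\widetilde\omega(\nu):=H^{-1}\sum_k\omega(k)w_k(\nu)$ and $M:=k_0/H$.
By Lemma \ref{lem_crossing}\,(1), we have to bound the integral of $\widetilde\omega$ against $\sigma_{f,g}$ over $\nu\ne in/2$.
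By Lemma \ref{lem_Wilson}\,(3) and (\ref{formula_gap}), the imaginary $\nu$ and the $\nu\in[0,1]$ contribute $O(k_0^{-\eta})$.

The transpose ${}^t\cL$ is the sum of a second difference with coefficient $C_k=O(k^2)$ and a first difference with coefficient $A_k-C_k=O(k)$, and both coefficients are rational in $k$.
Hence $M^{-2j}({}^t\cL)^j\omega$ satisfies (\ref{formula_omega}) for each $j$.
We sum by parts $j$ times using (\ref{formula_rec}), and then apply Lemma \ref{lem_Wilson}\,(1), (2). This gives
\[ |\widetilde\omega(\nu)|\ll_j\min\bigl(1,(M/\nu)^{2j}\bigr)\,|\mathbf c(\nu)|\times\begin{cases}k_0^{-n}&(1\le\nu\le ck_0/4),\\ k_0&(\nu>ck_0/4).\end{cases} \]
By Lemma \ref{lem_crossing}\,(2), we have $\int_{T\le\nu\le2T}|\mathbf c|\,d|\sigma_{f,g}|\ll T^{n+\frac12}$. We sum over dyadic $T$ with $j$ large.
The first range contributes $O(k_0^{-n}M^{n+\frac12})=O(k_0^{\frac12}H^{-n-\frac12})$. The second range is negligible, because $M\le k_0^{1-1/(2n+1)}$.

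If $\lambda=\mu$, polarization gives the same estimate for
\[ \int_X\langle f_\gamma\otimes g_\gamma,v_k\rangle\overline{\langle f'_\gamma\otimes g'_\gamma,v_k\rangle}\,d\gamma-\langle f,f'\rangle\langle g,g'\rangle. \]
We take $f'=g$ and $g'=f$, and use $v_k(y,x)=(-1)^kv_k(x,y)$. This proves the last assertion. \qed

\section{An inequality in the Fock space}\label{section_Fock}

In this section $n>360$ and $N:=n+1$, and implied constants depend only on $n$.

\subsection{Statement}

Let $\cF$ be the Fock space in the variables $z_0,\ldots,z_n$, with $\Vert z^\alpha\Vert^2=\alpha!$. Let
\[ \cN:=\sum_{i=0}^nz_i\partial_{z_i},\qquad Q:=z_0\partial_{z_0}-\sum_{i=1}^nz_i\partial_{z_i}. \]
On $\cF\otimes\cF$, with variables $(z,w)$, we consider the rotations
\[ U_\theta:=\exp\Bigl(\theta\sum_{i=0}^n(z_i\partial_{w_i}-w_i\partial_{z_i})\Bigr). \]

\begin{proposition}\label{prop_minor}
Let $L$ be large, let $m\in\BZ$, and let $F_1,F_2\in\cF$ be polynomials of degree at most $L$ such that
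\[ \Vert F_i\Vert\le1,\qquad QF_i=mF_i,\qquad \sup_z|F_i(z)|^2e^{-|z|^2}\le L^{5-N}. \]
Put $Y(\theta):=\langle U_\theta(F_1\otimes F_2),F_1\otimes F_2\rangle$, $\theta_0:=\frac12L^{-1/n}$ and $I:=[\theta_0,\frac\pi2-\theta_0]$. Then
\[ \int_I|Y(\theta)|\,d\theta\ll L^{-\frac74+\frac{85}n}. \]
\end{proposition}

For the proof we recall some standard facts (see \cite{F}). We give $\BC^N$ the Lebesgue measure divided by $\pi^N$, and write $[\xi,\zeta]:=\Im(\xi\cdot\overline\zeta)$.
The Weyl operators $W(\xi):=e^{-|\xi|^2/2}e^{\xi\cdot z}e^{-\overline\xi\cdot\partial}$ are unitary and satisfy $W(\xi)W(\zeta)=e^{i[\xi,\zeta]}W(\xi+\zeta)$.
The vectors $\Omega_\xi:=W(\xi)1$ give a resolution of the identity, and $|\langle\Omega_\xi,\Omega_\zeta\rangle|=e^{-|\xi-\zeta|^2/2}$.
The map $T\mapsto\widehat T(\xi):=\Tr(TW(\xi))$ extends to a unitary map from the Hilbert--Schmidt operators onto $L^2(\BC^N)$, and it takes products to twisted convolutions.

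Let $\widehat F_i(\xi):=\langle W(\xi)F_i,F_i\rangle$ and $p_i:=|\widehat F_i|^2$. These functions are even, since $F_i$ is even or odd.
We have $\int p_i\le1$, and the orthogonality relations give
\begin{equation}\label{formula_selfdual}
p_i(\xi)=\int p_i(\zeta)e^{2i[\xi,\zeta]}\,d\zeta.
\end{equation}
In particular $p_i$ is positive definite. Hence for every $\xi_0$,
\begin{equation}\label{formula_flat}
\int p_i(\xi)e^{-|\xi-\xi_0|^2}d\xi\le\int p_i(\xi)e^{-|\xi|^2}d\xi=\int|\langle F_i,\Omega_\xi\rangle|^4\,d\xi\le L^{5-N}.
\end{equation}
Also, $\overline\xi\cdot\partial$ has norm at most $|\xi|\sqrt L$ on polynomials of degree at most $L$, so
\begin{equation}\label{formula_decay}
|\widehat F_i(\xi)|\le e^{-|\xi|^2/2+2|\xi|\sqrt L}\le e^{-|\xi|^2/4}\qquad(|\xi|\ge8\sqrt L).
\end{equation}

Let $\rho_\theta\ge0$ be the partial trace, over the second factor, of the rank-one operator defined by $U_\theta(F_1\otimes F_2)$. Then
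\[ \widehat{\rho_\theta}(\xi)=\widehat F_1(\xi\cos\theta)\,\widehat F_2(\xi\sin\theta), \]
and the partial trace over the first factor is $\rho_{\pi/2-\theta}$.
Let $\Pi$ be the projection of $\cF$ onto $\{Q=m,\ \cN\le2L\}$. We will verify that
\begin{enumerate}
\item each $\Pi\rho_\theta$ has small norm,
\item the ranges of $\rho_\theta$ and $\rho_{\theta'}$ are almost orthogonal when $\theta'-\theta$ is small but not too small.
\end{enumerate}
Replacing $\theta$ by $\frac\pi2-\theta$ interchanges $F_1$ and $F_2$, so it is enough to treat $\theta\in[\theta_0,\frac\pi4]$. In this range $(\sin\theta)^{-2N}\ll L^3$.

\subsection{Proof of the bound for $\Pi\rho_\theta$}

We call $A\subset\BC^N$ \emph{sparse} if it meets every ball of radius one in a set of measure $O(L^{12-N})$. Put $\kappa:=L^{-1+26/N}$.

\begin{lemma}\label{lem_sparse}
Let $A$ be sparse. If $\widehat T$ is supported in $A$, then $\Vert\Pi T\Vert_\HS^2\ll\kappa\Vert T\Vert_\HS^2$. Moreover, $\int_Ap_i\ll\kappa$.
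\end{lemma}

\begin{proof}
We use a $TT^*$ argument. Let $r:=1-1/L$, $\phi_0:=L^{-1+13/N}$, $\phi_1:=L^{-13/N}$, and
\[ \Theta:=\int_{-\phi_1}^{\phi_1}\Bigl(1-\frac{|\phi|}{\phi_1}\Bigr)e^{-im\phi}\,R_\phi\,\frac{d\phi}{\phi_1},\qquad R_\phi:=r^{\cN}e^{i\phi Q}. \]
The Fej\'er kernel is non-negative, so $\Theta\ge r^{2L}\Pi$ and $\Vert\Pi T\Vert_\HS^2\ll\langle\Theta T,T\rangle_\HS$.
The range $|\phi|\le\phi_0$ contributes at most $2\kappa\Vert T\Vert_\HS^2$.

For the remaining $\phi$ we use Mehler's formula. In one variable it reads
\[ \Tr\bigl(u^{z\partial_z}W(\xi)\bigr)=\frac1{1-u}\exp\Bigl(-\frac{1+u}{1-u}\,\frac{|\xi|^2}2\Bigr)\qquad(|u|<1). \]
With $u=re^{\pm i\phi}$, this gives $|\widehat{R_\phi}(\xi)|\ll|\phi|^{-N}\exp(-c|\xi|^2/(L\phi^2))$ for some $c>0$.
The left multiplication by $R_\phi$ acts on $\widehat T$ by a kernel of absolute value $|\widehat{R_\phi}(\xi-\zeta)|$. By Schur's test on $A\times A$, for $\phi_0\le|\phi|\le\phi_1$ we get
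\[ \frac{|\langle R_\phi T,T\rangle_\HS|}{\Vert T\Vert_\HS^2}\ll|\phi|^{-N}L^{12-N}(1+L\phi^2)^N\ll L^{12}\bigl((L|\phi|)^{-N}+|\phi|^N\bigr)\ll L^{-1}. \]
This proves the first claim.

Next, let $T_i$ be the rank-one operator defined by $F_i$, and let $\widehat T=1_A\widehat F_i$. Since $\Pi T_i=T_i$, we have
$\Vert T\Vert_\HS^2=\langle T_i,\Pi T\rangle_\HS\ll\kappa^{1/2}\Vert T\Vert_\HS$. Hence $\int_Ap_i=\Vert T\Vert_\HS^2\ll\kappa$.
\end{proof}

\begin{lemma}\label{lem_norm}
For $\theta\in I$, we have $\Vert\Pi\rho_\theta\Vert_\HS^2\ll\kappa^3$.
\end{lemma}

\begin{proof}
We may assume $\theta\le\frac\pi4$. The set $A:=\{p_1\ge L^{-6}\}$ is sparse by (\ref{formula_flat}).
Define $T$ by $\widehat T(\xi)=1_A(\xi\cos\theta)\widehat{\rho_\theta}(\xi)$. Then
\[ \Vert\rho_\theta-T\Vert_\HS^2\le L^{-6}(\sin\theta)^{-2N}\ll L^{-3},\qquad\Vert\Pi T\Vert_\HS^2\ll\kappa\Vert T\Vert_\HS^2, \]
the latter by Lemma \ref{lem_sparse}. So it suffices to show $\Vert T\Vert_\HS^2\ll\kappa^2$.

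Let $\varphi(\zeta):=\int_Ap_1(\xi)e^{2i[\xi,\zeta]}d\xi$. By Lemma \ref{lem_sparse}, $|\varphi|\ll\kappa$. By (\ref{formula_selfdual}),
\[ \Vert T\Vert_\HS^2\ll\int_Ap_1(\xi)\,p_2(\xi\tan\theta)\,d\xi=\int p_2(\zeta)\,\varphi(\zeta\tan\theta)\,d\zeta. \]
For every $\zeta_0$, (\ref{formula_flat}) gives
\[ \int|\varphi(\zeta)|^2e^{-|\zeta-\zeta_0|^2}d\zeta\le\iint p_1(\xi)p_1(\xi')e^{-|\xi-\xi'|^2}d\xi\,d\xi'\le L^{5-N}. \]
Hence $|\varphi(\zeta\tan\theta)|^2$ has integral $O(L^{8-N})$ over each unit ball, and the set $A':=\{\zeta\mid|\varphi(\zeta\tan\theta)|\ge L^{-2}\}$ is sparse.
Using Lemma \ref{lem_sparse} once more, we get $\Vert T\Vert_\HS^2\ll L^{-2}+\kappa\int_{A'}p_2\ll\kappa^2$.
\end{proof}

\subsection{Proof of almost orthogonality}

Put $h_0:=L^{-1+32/N}/\theta_0$ and $h_1:=L^{-32/N}$.

\begin{lemma}\label{lem_orth}
If $\theta,\theta'\in[\theta_0,\frac\pi4]$ and $h_0\le\theta'-\theta\le h_1$, then $\Tr(\rho_\theta\rho_{\theta'})\le L^{-10}$.
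\end{lemma}

\begin{proof}
Let $\delta:=\cos^2\theta-\cos^2\theta'=\sin(\theta+\theta')\sin(\theta'-\theta)$, so that $L^{-1+32/N}\ll\delta\le L^{-32/N}$. Let
\[ b(\xi):=\widehat F_2(\xi\sin\theta)\overline{\widehat F_2(\xi\sin\theta')}\quad(|\xi|\le12\sqrt L),\qquad b(\xi):=0\quad(|\xi|>12\sqrt L). \]
Then $\int|b|\ll L^3$, and by (\ref{formula_flat}) the integral of $|b|$ over each unit ball is $O(L^{8-N})$.
By (\ref{formula_decay}), up to an error smaller than any power of $L$,
\[ \Tr(\rho_\theta\rho_{\theta'})=\int b(\xi)\bigl\langle\bigl(W(\xi\cos\theta)\otimes\overline{W(\xi\cos\theta')}\bigr)F_1\otimes\overline{F_1},\,F_1\otimes\overline{F_1}\bigr\rangle\,d\xi. \]
The operators in the integrand form a projective representation with multiplier $e^{i\delta[\xi,\zeta]}$.
By the Stone--von Neumann theorem, it is a multiple of $\xi\mapsto W(\sqrt\delta\,\xi)$. Hence it suffices to bound the operator norm of
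\[ Z:=\int b(\xi)W(\sqrt\delta\,\xi)\,d\xi. \]

This norm is at most that of the integral operator with kernel $\langle Z\Omega_y,\Omega_x\rangle$. Put $R:=12\sqrt{\delta L}\gg L^{16/N}$.
For $|x-y|\ge2R$ the kernel is $O(L^3e^{-|x-y|^2/8})$, and this part is negligible by Schur's test.
For the other part we cut $\BC^N$ into cubes of side $R$. Each cube interacts with $O(1)$ cubes, and we bound each block by its Hilbert--Schmidt norm. Thus, up to a negligible error,
\[ \Vert Z\Vert_\op^2\ll\sup_{y_0}\int e^{-|y-y_0|^2/R^2}\Vert Z\Omega_y\Vert^2\,dy. \]
Now $\langle W(\sqrt\delta\,\xi)\Omega_y,W(\sqrt\delta\,\zeta)\Omega_y\rangle$ is $e^{2i\sqrt\delta[\xi-\zeta,y]}$ times a factor of modulus at most one which does not depend on $y$. Integrating over $y$, we get
\begin{align*}
\Vert Z\Vert_\op^2&\ll R^{2N}\iint|b(\xi)b(\zeta)|e^{-R^2\delta|\xi-\zeta|^2}\,d\xi\,d\zeta\\
&\ll R^{2N}L^{11-N}\bigl(1+(R^2\delta)^{-N}\bigr)\ll L^{11}\bigl(\delta^N+(\delta L)^{-N}\bigr)\ll L^{-21}.\qedhere
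\end{align*}
\end{proof}

\subsection{Proof of Proposition \ref{prop_minor}}

Let $\Pi_\theta$ be the spectral projection of $\rho_\theta$ for the eigenvalues $\ge L^{-4}$. For $\theta,\theta'$ as in Lemma \ref{lem_orth}, we have
\[ \Vert\Pi_\theta\Pi_{\theta'}\Vert_\op^2\le\Tr(\Pi_\theta\Pi_{\theta'})\le L^8\Tr(\rho_\theta\rho_{\theta'})\le L^{-2}. \]
An arithmetic progression $(\theta_j)$ of step $h_0$ in a subinterval of $[\theta_0,\frac\pi4]$ of length $h_1$ has at most $L$ terms.
So $\Vert\sum_j\Pi_{\theta_j}\Vert_\op\le\max_i\sum_j\Vert\Pi_{\theta_i}\Pi_{\theta_j}\Vert_\op\le2$.
We integrate over the translates of the progression, add up $O(1/h_1)$ subintervals, and treat $\theta\ge\frac\pi4$ by symmetry. This gives
\begin{equation}\label{formula_Bessel}
\int_I\Vert\Pi_\theta F_i\Vert^2\,d\theta\ll\frac{h_0}{h_1}\ll L^{-1+65/n}.
\end{equation}

Next, we discard the terms with coefficients less than $L^{-2}$ from the Schmidt decomposition of $U_\theta(F_1\otimes F_2)$. We get
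\[ |Y(\theta)|\le L^{-2}+\bigl|\bigl\langle U_\theta(F_1\otimes F_2),\Pi_\theta F_1\otimes\Pi_{\pi/2-\theta}F_2\bigr\rangle\bigr|. \]
The vector $U_\theta(F_1\otimes F_2)$ has degree at most $2L$ and is an eigenvector of $Q\otimes1+1\otimes Q$.
Hence $\rho_\theta$ commutes with $Q$, and $\Pi_\theta F_1$ lies in the range of $\Pi$. By Lemma \ref{lem_norm},
\[ |Y(\theta)|-L^{-2}\le\Vert\Pi\rho_\theta\Vert_\op^{1/2}\,\Vert\Pi_\theta F_1\Vert\,\Vert\Pi_{\pi/2-\theta}F_2\Vert\ll\kappa^{3/4}\Vert\Pi_\theta F_1\Vert\,\Vert\Pi_{\pi/2-\theta}F_2\Vert. \]
By (\ref{formula_Bessel}) and the Cauchy--Schwarz inequality, $\int_I|Y|\ll L^{-2}+\kappa^{3/4}L^{-1+65/n}\ll L^{-7/4+85/n}$. \qed

\section{Proof of Theorem \ref{main_thm}}\label{section_proof}

\subsection{Realization in the Fock space}

The map
\[ z^\alpha\longmapsto\frac{\sqrt{(\lambda-1)!}}{(\lambda-1+|\alpha|)!}\,z_0^{\lambda-1+|\alpha|}z^\alpha \]
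is an isometry from $\cP_\lambda$ onto the polynomials in $\cF$ with $Q=\lambda-1$. It takes $\partial_{z_i}$ to $\partial_{z_0}\partial_{z_i}$, and hence takes the adjoint of $\partial_{z_i}$ to $z_0z_i$.
We identify $\cP_\lambda$ with its image. Let $P_j$ denote the Legendre polynomial.

\begin{lemma}\label{lem_Legendre}
For $v\in\cP_\lambda\otimes\cP_\lambda$, we have $\langle U_\theta v,v\rangle=\sum_l\Vert\pr_lv\Vert^2P_{l+\lambda-1}(\cos2\theta)$.
\end{lemma}

\begin{proof}
Let $J_+:=z_0\partial_{w_0}-\sum_{i\ge1}w_i\partial_{z_i}$ and $J_-:=J_+^*$. With $[J_+,J_-]=Q\otimes1-1\otimes Q$, these define a unitary action of $SU(2)$, and $U_\theta=\exp\theta(J_+-J_-)$.
This action commutes with $Q\otimes1+1\otimes Q$, with $z_0z_i+w_0w_i$, and with the adjoints of the latter.
The space $\cP_\lambda\otimes\cP_\lambda$ has weight zero, and the Casimir operator of $SU(2)$ acts on each $V_l$ by a scalar.

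Let $j:=l+\lambda-1$. The vector $z_0^{2\lambda-2+l}w_1^l$ is a highest weight vector of spin $j$, and it is killed by all $\partial_{z_0}\partial_{z_i}+\partial_{w_0}\partial_{w_i}$.
Its image under $J_-^j$ is therefore a non-zero vector of $E_l$. So $V_l$ has spin $j$, and the matrix coefficient of $U_\theta$ on a unit vector of weight zero and spin $j$ is $P_j(\cos2\theta)$.
\end{proof}

Let $k$ be large, and put $q:=1-1/k$ and $L:=3k\log^2k$. For $\gamma\in X$, let $F_1,F_2$ be the Taylor polynomials of degree $\lfloor k\log^2k\rfloor$ of
\[ c_0k^{-n/2}f_\gamma(qz),\qquad c_0k^{-n/2}g_\gamma(qz), \]
where $c_0>0$ is a small constant.

\begin{lemma}\label{lem_hyp}
For all $\gamma\in X$, the vectors $F_1,F_2$ satisfy the assumptions of Proposition \ref{prop_minor}. The omitted tails have norm $O(k^{-A})$ for every $A$.
\end{lemma}

\begin{proof}
The degrees in $\cF$ are at most $\lambda-1+2k\log^2k\le L$. By (\ref{formula_bdd}),
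\[ \Vert f_\gamma(q\,\cdot)\Vert^2\ll\int_0^1(1-q^2x)^{-\lambda}(1-x)^{\lambda-n-1}\,dx\ll k^n, \]
so $\Vert F_i\Vert\le1$ if $c_0$ is small.
By Cauchy's estimate, the homogeneous part $f_d$ of degree $d$ of $f_\gamma$ satisfies $|f_d(z')|\ll(1+d)^{\lambda/2}|z'|^d$ for $z'\in\BC^n$. This gives the bound for the tails.
Finally, $x^de^{-x^2/2}\le\sqrt{d!}$ for $x\ge0$. Applying this to $|z_0|$ and to $|z'|$, we get
\[ |F_1(z)|e^{-|z|^2/2}\ll k^{-n/2}\sum_dq^d(1+d)^{\lambda/2}\sqrt{\frac{d!}{(\lambda-1+d)!}}\ll k^{(3-n)/2}. \]
The square of this is $O(k^{4-N})$, which is at most $L^{5-N}$ for large $k$. The same holds for $F_2$.
\end{proof}

\subsection{Minor and major arcs}

Let $b_l(\gamma):=\Vert\pr_l(F_1\otimes F_2)\Vert^2\le1$. We apply (\ref{formula_Schur}) to a homogeneous orthonormal basis of $V_l$ and use (\ref{formula_decomp}). This gives
\begin{equation}\label{formula_bl}
\int_Xb_l\,d\gamma=\varpi(l)\,a_l(f,g)+O(k^{-A}),\qquad\varpi(l):=\frac{c_0^4\,q^{2l}}{k^{2n}(1-q^2)^n}\binom{l+n-1}{n-1}.
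\end{equation}
Note that $\varpi(k)\asymp1/k$.

Let $H:=k^{1/n}$. We fix a real even smooth function $\psi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put $\phi(x):=\frac1{2\pi}\int\psi(u)e^{-ixu}du$. For $l\in\BZ$, let
\[ c_l:=\delta_{lk}-\frac{1+(-1)^{l-k}}H\,\phi\Bigl(\frac{l-k}H\Bigr),\qquad
\mathcal K(t):=\sum_{l\in\BZ}c_l\bigl(l+\lambda-\tfrac12\bigr)P_{l+\lambda-1}(\cos t), \]
where $P_{-j-1}=P_j$. The terms with $|l-k|>k/4$ are negligible throughout.
By Lemma \ref{lem_Legendre} and the orthogonality of the Legendre polynomials,
\[ \sum_{l\ge0}c_lb_l=\int_0^\pi Y(t/2)\,\mathcal K(t)\sin t\,dt+O(k^{-A}). \]

By Poisson summation, $\sum_lc_le^{ilu}$ vanishes for $|u|\le1/H$, and so does its derivative. The Mehler--Dirichlet formula
\[ P_j(\cos t)=\frac1\pi\int_{-t}^t\frac{e^{i(j+1/2)u}}{\sqrt{2\cos u-2\cos t}}\,du \]
then shows that $\mathcal K(t)=0$ for $t\le1/H$. Since $c_l=0$ unless $l\equiv k\pmod2$, we also have $\mathcal K(t)=0$ for $t\ge\pi-1/H$.
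Thus only $t/2\in I$ contributes. Bernstein's inequality $|P_j(\cos t)|\sqrt{\sin t}\ll j^{-1/2}$ gives $|\mathcal K(t)|\sin t\ll k^{1/2}$.
Therefore Proposition \ref{prop_minor} yields, uniformly in $\gamma$,
\[ \sum_{l\ge0}c_lb_l\ll k^{1/2}L^{-\frac74+\frac{85}n}\ll k^{-\frac54+\frac{90}n}. \]

We integrate this over $X$, insert (\ref{formula_bl}), and divide by $\varpi(k)$. We obtain
\[ a_k(f,g)=\frac1H\sum_l\omega(l)\,a_l(f,g)+\frac{(-1)^k}H\sum_l\omega(l)(-1)^la_l(f,g)+O\bigl(k^{-\frac14+\frac{90}n}\bigr). \]
Here $\omega(l)$ is $\phi((l-k)/H)\,\varpi(l)/\varpi(k)$, multiplied by a fixed smooth cutoff in $l/k$ which equals $1$ on $[\frac34,\frac54]$ and is supported in $[\frac12,2]$.
This function satisfies (\ref{formula_omega}) with $k_0=k$, and $H^{-1}\sum_l\omega(l)=1+O(H/k)$.
Since $k^{1/2}H^{-n-1/2}\le k^{-1/2}$, Theorem \ref{main_thm2} shows that the first two terms on the right hand side equal
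\[ \Vert f\Vert^2\Vert g\Vert^2+(-1)^k|\langle f,g\rangle|^2+O(k^{-\eta}+k^{-1/2}). \]
This completes the proof of Theorem \ref{main_thm}. \qed

\end{document}
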